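\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ave}[1]{\langle#1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
Pseudointegrable polygons are the basic examples of billiards which lie between integrability and chaos, and their eigenfunctions have long been expected to be multifractal in momentum space. Proofs of multifractality in quantum chaos have so far rested on explicit formulae for the eigenfunctions, in models such as point scatterers and star graphs.

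We prove that every rational polygon which is not integrable has multifractal eigenfunctions. The fractal exponents, defined by the mean R\'enyi entropy of the momentum distribution, satisfy $0<D_1<D_q\leq1$ for $\frac12<q<1$, with gaps that persist in the semiclassical limit. The gap between $D_1$ and $D_q$ also holds individually for a positive proportion of the eigenfunctions.

No randomness, genericity or Diophantine condition is assumed. The proof relates the entropies to the Teichm\"uller flow.
\end{abstract}

\title[Multifractal eigenfunctions]{Multifractal eigenfunctions\\ for pseudointegrable billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The billiard flow in a rational polygon preserves a family of surfaces in phase space. For rectangles and three special triangles these surfaces are tori. In every other case their genus is at least two, and following Richens and Berry \cite{RB81} the billiard is called pseudointegrable. Numerically, the spectra of such billiards resemble those found at the Anderson transition. Since Wegner \cite{W80}, eigenfunctions at that transition have been understood to be {\em multifractal}: their moments scale with exponents $D_q$ which depend on $q$. Bogomolny and Schmit \cite{BS04} predicted that the eigenfunctions of pseudointegrable billiards have non-trivial fractal exponents in momentum space. They supported this by computations for the barrier billiard; see also \cite{B21}.

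The rigorous results on polygons are of a different nature. Marklof and Rudnick \cite{MR12} proved that almost all eigenfunctions equidistribute in position space, and Hippi and Mikkelsen \cite{HM26} have studied quantum mixing there. Hassell, Hillairet and Marzuola \cite{HHM09} showed that eigenfunctions cannot avoid a neighbourhood of the vertices. In momentum space, Friedland and Uebersch\"ar \cite{FU19} constructed quasimodes which concentrate on finitely many directions. None of these results addresses the scaling of moments.

The mathematical study of multifractality in quantum chaos was begun by Keating and Uebersch\"ar \cite{KU22}, who treated the arithmetic \v{S}eba billiard as a model of a pseudointegrable system and left Euclidean billiards for future work. Later papers deal with star graphs \cite{KU22b,N26} and with point-like potentials in dimension at least five \cite{KU26}. These works use explicit expressions for the eigenfunctions, or for the measures attached to them. No such expression is available in a polygon.

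In this paper we prove multifractality for the polygons themselves. The result holds for every pseudointegrable polygon, including the barrier billiard and the right triangle with angle $\pi/8$ considered in \cite{BS04}, and the scaling is by powers of the wave number.

We use the theorems of Eskin, Mirzakhani and Mohammadi \cite{EM18,EMM15}, Chaika and Eskin \cite{CE15}, and Smillie and Weiss \cite{SW04} on translation surfaces. Several ideas also come from earlier work. Twisted cohomology was used by Forni \cite{F22} to study spectral measures of translation flows, in parallel with the spectral cocycle of Bufetov and Solomyak \cite{BuS20}; both go back to Veech's criterion \cite{V84}. Our test functions include a version of the superscars of \cite{BS04}. Summing entropy over scales is a standard device of fractal geometry \cite{HS12}.

\section{Background and statement of the results}

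\subsection{Mathematical formulation of the problem}
Let $P\subset\R^2$ be a bounded connected polygonal domain; holes and slits are allowed. We assume that $P$ is {\em rational}: the linear parts of the reflections in its sides generate a finite group $\Gamma$. Let $\psi_j$ be an orthonormal basis of Dirichlet eigenfunctions, $-\Delta\psi_j=k_j^2\psi_j$, extended by zero to $\R^2$. The momentum distribution of $\psi_j$ is the probability density
$$\mu_j(\xi)=\frac1{4\pi^2}\Big|\int_P\psi_j(x)e^{-i\xi\cdot x}dx\Big|^2.$$
We write $\ave{\cdot}_K$ for the mean over the indices with $K\leq k_j\leq2K$. By Weyl's law there are $\asymp K^2$ of them.

\begin{defn}
For $q>\frac12$ the {\bf R\'enyi entropies} of $\psi_j$ are
$$H_q(\psi_j)=\frac1{1-q}\log\int\mu_j^q\,d\xi\quad(q\neq1),\qquad H_1(\psi_j)=-\int\mu_j\log\mu_j\,d\xi.$$
The {\bf fractal exponents} at wave number $K$ are
$$D_q(K)=\frac{\ave{H_q(\psi_j)}_K}{\log K}.$$
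\end{defn}

The entropy is non-increasing in $q$. It is bounded below by a constant, because $\mu_j\leq|P|/4\pi^2$. One may instead expand $\psi_j$ in a Fourier series on a rectangle whose interior contains $\overline P$, as proposed in \cite{KU22}. By the Plancherel--P\'olya inequalities this changes $H_q$, $q\neq1$, only by $O(1)$.

The scaling parameter is $K$ because about $K$ independent plane waves lie near the circle $|\xi|=k_j$. The following proposition, proved in section \ref{sec-aux}, confirms this normalization.

\begin{prop}\label{upper}
For $q>\frac12$ we have $D_q(K)\leq1+O(1/\log K)$.
\end{prop}

\subsection{A first example: integrable polygons}
If all interior angles have the form $\pi/m$ with $m$ an integer, there is a basis of eigenfunctions each of which is a sum of at most $|\Gamma|$ plane waves. Then $H_q=O(1)$, and $D_q(K)\to0$ for all $q>\frac12$. At the other extreme, the random waves which model chaotic billiards have all exponents equal to $1$. In both cases one exponent describes all the moments. We speak of {\em multifractality} when the exponent depends on $q$.

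\subsection{A multifractal regime: pseudointegrable polygons}
For some polygons the unfolded surface is a branched cover of a torus. We call these {\em almost integrable}. Their spectrum splits into {\em old} eigenfunctions, which are pulled back from the torus, and {\em new} ones, which have zero sum on each fibre. For these polygons we require each $\psi_j$ to be either old or new. For all others the basis is arbitrary.

\begin{thm}[Multifractality of pseudointegrable billiards]\label{main}
Let $P$ be a rational polygon with at least one interior angle not of the form $\pi/m$, and let $\frac12<q<1$. There is $c=c(P,q)>0$ such that, for all sufficiently large $K$,
\begin{equation}\label{mean}
D_1(K)\geq c\qquad\text{and}\qquad D_q(K)-D_1(K)\geq c.
\end{equation}
Moreover, at least $cK^2$ of the eigenfunctions with $K\leq k_j\leq2K$ satisfy
\begin{equation}\label{individual}
H_q(\psi_j)-H_1(\psi_j)\geq c\log K.
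\end{equation}
\end{thm}

With Proposition \ref{upper} this gives $c\leq D_1(K)\leq1-c+o(1)$. Thus the information dimension lies strictly between its integrable and chaotic values. By monotonicity, $D_q$ exceeds $D_{q'}$ by a definite amount whenever $\frac12<q<1\leq q'$.

\begin{remark}
The inequality \eqref{individual} cannot hold for almost all eigenfunctions of every pseudointegrable polygon. In the symmetric barrier billiard half of the eigenfunctions are old, and can be chosen with bounded entropy. We do not prove that $D_q(K)$ converges, nor that it stays positive or varies in the range $q>1$. In particular the value $D_2\approx0.5$ found numerically in \cite{BS04} remains unexplained here.
\end{remark}

The mechanism is as follows. Consider a direction at an angle $1/M$ from a periodic direction. A wave can accumulate in a cylinder of periodic orbits only if its momentum is resonant. The Fourier transform therefore has isolated peaks, with tails which decay like the inverse distance, much as in the \v{S}eba billiard. The distant tails carry a share $O(1/M)$ of the $L^2$ mass, but the much larger share $M^{1-p}$ of the $L^p$ mass if $1<p<2$. The Teichm\"uller flow reproduces this situation at a positive proportion of all scales.

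The difficulty is that peaks and tails are multiplied by an unknown pattern, created at the finer scales, whose $L^p$ norm might cancel the effect. We express the pattern as a twisted homology class which is analytic in the energy, and show that it cannot follow the peaks as they move with the energy. We then bound the tails from below by expanding a superscar in eigenfunctions.

\section{Background on rational billiards}\label{sec-back}

\subsection{Spectral theory and unfolding}
Gluing the copies $gP$, $g\in\Gamma$, along corresponding sides gives a compact connected translation surface $X$ on which $\Gamma$ acts. We scale $P$ so that $X$ has area one. The set $\Sigma$ of cone points is non-empty under the hypothesis of Theorem \ref{main}. The functions
$$\Psi_j(gx)=|\Gamma|^{-1/2}\det(g)\,\psi_j(x)$$
solve the Helmholtz equation on $X\setminus\Sigma$. They form an orthonormal basis of the space of $u\in L^2(X)$ with $u\circ g=\det(g)u$ for all $g\in\Gamma$. Inner products are linear in the first variable.

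The {\em periods} of $X$ are the holonomy vectors of closed curves. They form a lattice exactly when $X$ covers a torus. Otherwise there are arbitrarily short non-zero periods. Until section \ref{sec-torus} we assume that $X$ does not cover a torus.

\subsection{Renormalization}
For a unit vector $\theta$ and $L\geq1$, let $X_{\theta,L}$ be the surface $X$ with the coordinates
$$y=L\,x\cdot\theta^\perp,\qquad s=L^{-1}x\cdot\theta.$$
We call $y$ horizontal and $s$ vertical, and write $\xi=(\eta,\kappa)$ for the dual variables. In these coordinates
\begin{equation}\label{helm}
(\partial_s^2+L^4\partial_y^2+\kappa_j^2)\Psi_j=0,\qquad\kappa_j=Lk_j.
\end{equation}
Let $\cM$ be the closure of the $SL(2,\R)$-orbit of $X$ in its stratum. We use three facts.
\begin{itemize}
\item[(F1)] Up to scaling, $\cM$ is locally a finite union of pieces of equal dimension, each defined by requiring the classes $[dy]$ and $[ds]$ to lie in a real linear subspace of the cohomology relative to $\Sigma$ \cite{EM18,EMM15}.
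\item[(F2)] There is a probability measure with support $\cM$ such that, for each $\phi\in C_c(\cM)$ and almost every $\theta$, the mean of $\phi(X_{\theta,e^t})$ over $0\leq t\leq t_1$ tends to the integral of $\phi$ as $t_1\to\infty$ \cite[Theorem 1.1]{CE15}.
\item[(F3)] $\cM$ contains a vertically periodic surface, that is, a union of vertical cylinders and vertical saddle connections \cite{SW04}.
\end{itemize}

\begin{lem}
$\cM$ contains a vertically periodic surface $Z$ which does not cover a torus.
\end{lem}
\begin{proof}
Start from the surface in (F3), and vary $[ds]$ slightly within a subspace given by (F1), keeping $[dy]$ fixed. The surface stays vertically periodic. If all these surfaces covered tori, the absolute class of each such $[ds]$ would lie in one of countably many rational planes. The image of the subspace in absolute cohomology would then be a rational plane. So an open subset of $\cM$ would consist of torus covers, and $X$ would be one.
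\end{proof}

\subsection{Twisted chains near a periodic direction}
Fix $Z$. We denote its vertical cylinders by $\alpha$ and its vertical saddle connections by $\sigma$. Cut each cylinder along a saddle connection $\tau_\alpha$ which crosses it. This gives a cell structure with vertices $\Sigma$, edges $\sigma$ and $\tau_\alpha$, and faces $\alpha$.

Let $M$ be a large power of two, and shear $Z$ by $(y,s)\mapsto(y+s/M,s)$. Let $\cV_M$ be an open neighbourhood of the resulting surface in $\cM$, on which the cell structure persists and the edge vectors vary by at most $M^{-2}$. The surfaces $Y\in\cV_M$ have bounded geometry, uniformly in $M$.

On such a surface each $\sigma$, and the holonomy $h_\alpha$ of each cylinder, has horizontal component $\asymp1/M$ and vertical component $\asymp1$. The upward flow from $\sigma$ enters one cylinder and stays there for a time at least $t_0M$, where $t_0>0$ depends only on $Z$. During this time the regions swept out from the various $\sigma$ are embedded and disjoint.

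Develop each face and each edge in the plane near the origin, with $\sigma$ placed as a side of the face which the flow enters from it. Let $C_1$ and $C_2$ be the Hermitian spaces with the edges and the faces as orthonormal bases. Define $\partial_\xi:C_2\to C_1$ by
$$\partial_\xi\alpha=\sum_{\text{sides of }\alpha}\pm e^{-i\xi\cdot t}\,[\text{edge}],$$
where the side is the translate by $t$ of the developed edge. Two chains are {\em congruent} if they differ by an element of the image of $\partial_\xi$. Put
$$d(\eta,\kappa)=\min_\alpha\dist(\xi\cdot h_\alpha,2\pi\Z).$$
For fixed $\kappa$, the values of $\eta$ with $\xi\cdot h_\alpha\in2\pi\Z$ are the {\em resonances} of $\alpha$. Their spacing is $\asymp M$.

The edge $\tau_\alpha$ occurs only in $\partial_\xi\alpha$, with a coefficient of modulus $|1-e^{-i\xi\cdot h_\alpha}|$. Hence, if $d>0$,
\begin{equation}\label{elim}
\text{each }z\in C_1\text{ is congruent to a unique }v=\sum_\sigma v_\sigma\sigma,\quad\text{and }|v|\ll|z|/d.
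\end{equation}
Finally let $W(\xi)=\bigwedge_\alpha\partial_\xi\alpha$. For real $\xi$ we have $|W|\ll1$ and
\begin{equation}\label{wedge}
|z\wedge W|=|W|\,\dist(z,\partial_\xi C_2).
\end{equation}

\begin{lem}\label{twist}
Given $\epsilon>0$ there is $\delta>0$ such that, for large $M$ and $Y\in\cV_M$, we have $|W|\geq\delta$ on all but a proportion $\epsilon$ of the integer unit squares in any coordinate rectangle with sides at least $M$.
\end{lem}
\begin{proof}
Choose a closed curve on $Z$ with a very short non-zero period, and let $h$ be its period on $Y$. For large $M$ the two periods have comparable length. An element of the kernel of $\partial_\xi$ assigns numbers to the faces which agree across each edge up to the phases in $\partial_\xi$. It can be non-zero only if $e^{i\xi\cdot h}=1$. The phases range over a compact set, so $|W|$ is bounded below where $|e^{i\xi\cdot h}-1|\geq|h|$. The remaining set consists of strips of width $O(1)$ and spacing $2\pi/|h|$. It meets a proportion $O(|h|)$ of the squares.
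\end{proof}

\section{An estimate for the periods of an eigenfunction}\label{sec-periods}

Let $T=2^n\asymp K^\beta$, where $\beta>0$ is a small absolute constant. Fix a closed arc of directions which meets no axis of a reflection in $\Gamma$. In this section and the next, $\theta$ lies in this arc, $T^{1/2}\leq L\leq T$, and $Y=X_{\theta,L}\in\cV_M$. We keep $M$ fixed as $K\to\infty$, and consider $|\eta|\leq2T$ and $\kappa\in[LK,2LK]$.

By $\cK$ we denote a unit interval in this range of $\kappa$, and also the set of $j$ with $\kappa_j\in\cK$. A sequence is {\em negligible} if its norm in each $\ell^2(\cK)$ is at most $T^{O(1)}K^{-1/5}$. All exponents written $O(1)$ are absolute. We choose $\beta$ so that the negligible terms below are $O(T^{-10})$.

If $f_\kappa\in L^2(X)$ depends smoothly on $\kappa$ in an interval of length $r$, then the inequalities of Sobolev and Bessel give
\begin{equation}\label{bessel}
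\sum_{\kappa_j\text{ in the interval}}|\ave{\Psi_j,f_{\kappa_j}}|^2\ll\sup_\kappa\big(\|f_\kappa\|^2+r^2\|\partial_\kappa f_\kappa\|^2\big).
\end{equation}

\subsection{Transport}
Let $\gamma$ be a non-vertical segment in $Y$, developed as a graph $s=s_\gamma(y)$. The vertical flow from $\gamma$ maps the vertical strip over $\gamma$ into $Y$; the map is defined almost everywhere. For an amplitude $a(y,s)$ on the strip, let $f(\gamma,a,\xi)\in L^2(X)$ be the push-forward of $ae^{i(\eta y+\kappa s)}$.

We call $(\gamma,a)$ {\em tame} if $a$ is smooth on the open strip, and if $\gamma$, the support of $a$ and the derivatives of $a$ up to order three are bounded by $T^{O(1)}$. A family depending on $\kappa$ is tame if it and its $\kappa$-derivative are.

\begin{lem}\label{transport}
Let $(\gamma,a)$ be tame, and put
$$\cR_j(a,\kappa)=(\kappa_j-\kappa)\ave{\Psi_j,f(\gamma,a,\xi)}-i\ave{\Psi_j,f(\gamma,\partial_sa,\xi)}.$$
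Then
\begin{equation}\label{resid}
\sum_j\frac{|\cR_j(a,\kappa)|^2}{(1+|\kappa_j-\kappa|)^2}\leq T^{O(1)}K^{-2/5}.
\end{equation}
If $a_\kappa$ is a tame family with $\int a_\kappa\,ds=0$ for all $y$ and $\kappa$, then the sequence $\ave{\Psi_j,f(\gamma,a_{\kappa_j},(\eta,\kappa_j))}$ is negligible.
\end{lem}
\begin{proof}
Two transverse segments of length $T^{O(1)}$ meet in at most $T^{O(1)}$ points. So on the support of $a$ the map from the strip to $Y$ has multiplicity $T^{O(1)}$, and it is a local isometry into $Y\setminus\Sigma$ except over $T^{O(1)}$ values of $y$. Multiply $a$ by a smooth function of $y$ which vanishes near these values and near the ends of $\gamma$, and equals $1$ at distance $K^{-2/5}$ from them. By Bessel's inequality the part removed contributes $T^{O(1)}K^{-2/5}$ to \eqref{resid}.

For the remaining amplitude, integration by parts in \eqref{helm} gives
$$(\kappa_j^2-\kappa^2)\ave{\Psi_j,f(\gamma,a,\xi)}-2i\kappa\ave{\Psi_j,f(\gamma,\partial_sa,\xi)}=\ave{\Psi_j,u},$$
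where $u$ is independent of $j$ and $\|u\|\leq T^{O(1)}K^{4/5}$. Divide by $\kappa_j+\kappa\geq K$ and apply Bessel's inequality to obtain \eqref{resid}.

For the last statement write $a_\kappa=\partial_sA_\kappa$ with $A_\kappa$ tame. The sequence in question is $i\cR_j(A_{\kappa_j},\kappa_j)$. The $\kappa$-derivative of $\cR_j(A_\kappa,\kappa)$ is $\cR_j(\partial_\kappa A_\kappa+isA_\kappa,\kappa)$. Now use \eqref{resid} and the Sobolev inequality on $\cK$.
\end{proof}

Fix a smooth $b_0\geq0$ of integral one, with compact support in $(0,t_0)$, and put $b_r(t)=r^{-1}b_0(t/r)$. The {\em period} of $\Psi_j$ over an oriented segment is
$$\Pi_j(\gamma,\eta)=\pm\ave{\Psi_j,f(\gamma,b_{T^{-5}}(s-s_\gamma(y)),(\eta,\kappa_j))},$$
where the sign is that of $dy$ along $\gamma$. We extend $\Pi_j$ linearly to $C_1$. Translating the development by $t$ multiplies the period by $e^{-i(\eta,\kappa_j)\cdot t}$. We only use horizontal segments and parts of edges.

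By Lemma \ref{transport}, replacing $b_{T^{-5}}$ by another tame kernel of integral one changes the period negligibly. The total period around a polygon contained in a face is negligible too: cut it into vertical trapezoids, and apply the lemma to the difference between top and bottom. In particular, with $\xi=(\eta,\kappa_j)$, {\em congruent chains have the same period up to a negligible error}, provided that their difference is the boundary of a chain of norm $T^{O(1)}$.

Using the kernel $b_1$ in \eqref{bessel}, we find for segments of bounded length at bounded height that
\begin{equation}\label{edge}
\|\Pi_j(\gamma,\eta)\|_{\ell^2(\cK)}\ll1.
\end{equation}
For $\gamma=\sigma$ we may use the kernel $b_M$. The test function then has norm $O(1/M)$, and its $\kappa$-derivative has norm $O(1)$. If $\cI=\{j:|\kappa_j-\kappa|\leq R/M\}\subset\cK$ and $R\geq1$, this gives
\begin{equation}\label{sigma}
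\|\Pi_j(\sigma,\eta)\|_{\ell^2(\cI)}\ll R/M.
\end{equation}

\subsection{The Fourier transform as a period}
Let $\Omega=\Gamma\times[-\varrho_0,\varrho_0]$, where $\varrho_0\geq1$ is a constant. For $\omega=(g,\varrho)\in\Omega$ define
$$F_j(\eta,\omega)=L^{1/2}\int_{gP}\Psi_j\,e^{-i(\eta y+(\kappa_j+L\varrho)s)}\,dy\,ds.$$
Up to a constant factor, $|F_j|^2\,d\eta\,d\varrho$ is the momentum distribution of $\psi_j$ near the points $k_jg^{-1}\theta$. A {\em window} is a unit interval of $\eta$ with integer endpoints.

\begin{lem}\label{pattern}
There is a chain $\zeta(\eta,\kappa,\omega)\in C_1$, entire in $\kappa$ and independent of $j$, such that
\begin{equation}\label{formula}
\|F_j(\eta,\omega)-\Pi_j(\zeta(\eta,\kappa_j,\omega),\eta)\|_{\ell^2(\cK)}\ll L^{-1/2}.
\end{equation}
It satisfies $|\zeta|\ll L^{1/2}e^{C|\im\kappa|}$ and, for each window $I$,
\begin{equation}\label{sieve}
\int_I\sup_{\kappa\in\cK}|\zeta(\eta,\kappa,\omega)|^2d\eta\ll1.
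\end{equation}
\end{lem}
\begin{proof}
The polygon $gP$ has width $O(L)$ and height $O(1/L)$. Let $\gamma_s$ be its horizontal slice at height $s$. Smoothing the test function in $F_j$ along the flow with $b_{T^{-5}}$ changes it appreciably only on a set of area $O(LT^{-5})$. So by \eqref{bessel}
$$F_j=L^{1/2}\int e^{-iL\varrho s}\,\Pi_j(\gamma_s,\eta)\,ds+O_{\ell^2(\cK)}(T^{-1}).$$

The slice crosses $O(1)$ edges per unit length. At each crossing choose an endpoint of the edge, and move each piece between consecutive crossings to the boundary of its face. The partial edges cancel in pairs. Up to a negligible error, $\Pi_j(\gamma_s,\eta)$ is therefore the period of a chain
$$z_s=\sum_mz_{s,m}\,e^{-i(\eta y_m+\kappa s_m)},\qquad\kappa=\kappa_j,$$
plus the periods of $O(1)$ segments of bounded length at the ends. Here $z_{s,m}\in C_1$ and $s_m$ are bounded, there are $O(L)$ terms, and each unit interval contains $O(1)$ of the $y_m$.

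Put $\zeta=L^{1/2}\int e^{-iL\varrho s}z_s\,ds$. By \eqref{edge} the end segments contribute $O(L^{-1/2})$, which proves \eqref{formula}. The pointwise bound is immediate. The large sieve inequality gives $\int_I(|z_s|^2+|\partial_\kappa z_s|^2)\,d\eta\ll L$ for real $\kappa$, and \eqref{sieve} follows by the Sobolev inequality.
\end{proof}

\section{Multifractality at one scale}\label{sec-scale}

We write $\|\cdot\|_{p,S}$ for the norm of $L^p(S\times\Omega)$.

\begin{prop}\label{block}
Let $1<p\leq2$. There are constants $\varrho_0$, $C$ and a power of two $R_0$ with the following property, for all large $M$ and $K\geq K_0(M)$. Suppose that $X_{\theta,L}\in\cV_M$, and let $J\subset[0,2T]$ consist of $R_0M$ consecutive windows. Then there is a set $\cG$ of indices with $K\leq k_j\leq2K$, and for $j\in\cG$ there are unions of windows $J_j''\subset J_j'\subset J$, such that
\begin{equation}\label{shares}
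\frac{\|F_j\|_{p,J_j''}^p}{\|F_j\|_{p,J_j'}^p}\geq\frac{M^{1-p}}C,\qquad\frac{\|F_j\|_{2,J_j''}^2}{\|F_j\|_{2,J_j'}^2}\leq\frac CM,
\end{equation}
and
\begin{equation}\label{total}
\sum_{j\in\cG}\|F_j\|_{2,J_j'}^2\geq\frac{LK}C.
\end{equation}
\end{prop}

We need the following relative of Cartan's estimate, proved in section \ref{sec-aux}.

\begin{lem}\label{subh}
Given $C,\epsilon>0$ there is $\lambda>1$ with the following property. Let $A\geq3$, and let $u$ be subharmonic on $\C$ with $-A\leq u(z)\leq A+C|\im z|$. In any real interval of length at least $A$, the set of $x$ for which $\sup_{|z-x|\leq3}u(z)>u(x)+\log\lambda$ has relative measure at most $\epsilon$.
\end{lem}

The rest of this section proves Proposition \ref{block}. We choose constants $\delta_0,R_0,R,R_1,\epsilon$ in this order, put $\varrho_0=2R_1$, and then take $M$ and finally $K$ large. Implied constants may depend on $p$, $\delta_0$ and $R_0$. A star, as in $\ll_*$, means that they may also depend on $R$, $R_1$ and $\epsilon$. They never depend on $M$.

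\subsection{Good windows}
Put $Q=\zeta\wedge W$ and, for a window $I$,
$$A_I(\kappa)=L^{-10}+\int_{I\times\Omega}|Q(\eta,\kappa,\omega)|^p\,d\eta\,d\omega.$$
The function $\log A_I$ is subharmonic, and satisfies the hypothesis of Lemma \ref{subh} with $A\asymp\log L$.

Let $\cK\subset[LK,2LK]$ have integer endpoints. Let $a_I$ be the supremum of $A_I$ on the complex $2$-neighbourhood of $\cK$, and $Q^*(\eta,\omega)$ the supremum of $|Q|$ on its $1$-neighbourhood. By the mean value inequality,
\begin{equation}\label{Qstar}
\|Q^*\|_{p,I}^p\ll a_I.
\end{equation}
Call $I$ {\em good} if $|W|\geq\delta$ on $I\times\cK$, and $A_I\geq a_I/\lambda$ on $\cK$ outside a set of measure $\epsilon$. By Lemmas \ref{twist} and \ref{subh}, the latter with $\epsilon^2$ in place of $\epsilon$, we can choose $\delta$ and $\lambda$ independently of $M$ so that, for at least half of the intervals $\cK$, all but a proportion $O(\epsilon)$ of the windows in $J$ are good.

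Fix such a $\cK$. Let $J'$ be the union of the good windows in $J$, and put
$$B=\sum_{I\subset J'}a_I.$$

\subsection{Choice of the energy}
For $\kappa\in\cK$, let $J''$ be the union of the good windows on which $d(\eta,\kappa)\geq\delta_0$. We can choose $\kappa$ in the middle half of $\cK$ so that:
\begin{itemize}
\item[(i)] $J'$ contains the $R_1$-neighbourhood of every resonance in the middle half of $J$;
\item[(ii)] $\sum_{I\subset J''}A_I(\kappa)\geq B/2\lambda$;
\item[(iii)] $\|Q^*/(1+Md(\cdot,\kappa))\|_{p,J'}^p\ll B/M$.
\end{itemize}
Indeed, $\xi\cdot h_\alpha$ varies at a rate $\asymp1$ in $\kappa$ and $\asymp1/M$ in $\eta$. A given window lies within $R_1$ of a resonance for a set of $\kappa$ of measure $O(R_1/M)$. There are $O(\epsilon M)$ windows which are not good, so (i) fails on a set of measure $O(\epsilon R_1)$.

A given good window lies in $J''$ and satisfies $A_I\geq a_I/\lambda$, except for $\kappa$ in a set of measure at most $C_Z(\delta_0+\epsilon)$. Markov's inequality with the weights $a_I$ gives (ii) for most $\kappa$, if $\delta_0$ and $\epsilon$ are small. Finally $\int_\cK(1+Md)^{-p}d\kappa\ll1/M$ because $p>1$. With \eqref{Qstar} this gives (iii) for most $\kappa$.

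From now on $\kappa$ is fixed, and $\cI=\{j:|\kappa_j-\kappa|\leq R/M\}$.

\subsection{Pointwise bounds}
Let $\eta\in J'$ and $j\in\cI$. By \eqref{wedge}, $\zeta(\eta,\kappa_j,\omega)$ is congruent to a chain of norm at most $Q^*/\delta$. If $Md(\eta,\kappa)\ll R$ we bound the period of this chain by \eqref{edge}. Otherwise $d(\eta,\kappa_j)\asymp d(\eta,\kappa)$, and we use \eqref{elim} and \eqref{sigma}. In both cases \eqref{formula} gives
\begin{equation}\label{peak}
\|F_j(\eta,\omega)\|_{\ell^2(\cI)}\ll_*\frac{Q^*}{1+Md(\eta,\kappa)}+L^{-1/2}.
\end{equation}

For $\eta\in J''$, let $v(\eta,\kappa',\omega)$ be the combination of the $\sigma$ congruent to $\zeta(\eta,\kappa',\omega)$. It is holomorphic for $\kappa'$ in a disc of radius $\asymp\delta_0$ about $\kappa$. There $Q=v\wedge W$, and comparing the coefficients of $\sigma\wedge\bigwedge_\alpha\tau_\alpha$ shows that $|v|\asymp|Q|$. By Cauchy's estimate, replacing $\kappa_j$ by $\kappa$ changes $v$ by $O(RQ^*/M)$. Writing $v$ for the value at $\kappa$, we obtain from \eqref{sigma} and \eqref{formula} that
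\begin{equation}\label{tail}
F_j=\sum_\sigma v_\sigma\Pi_j(\sigma,\eta)+E_j,\qquad\|E_j\|_{\ell^2(\cI)}\ll_*\frac{Q^*}{M^2}+L^{-1/2}.
\end{equation}
Using instead $|v(\eta,\kappa_j,\omega)|\ll\sup_\cK|\zeta|$, together with \eqref{sigma} and \eqref{sieve}, we get
\begin{equation}\label{tail2}
\sum_{j\in\cI}\|F_j\|_{2,J''}^2\ll_*1/M.
\end{equation}

\subsection{Superscars}
Put $f_\sigma(\eta)=f(\sigma,b_M(s-s_\sigma(y)),(\eta,\kappa))$, so that $\|f_\sigma\|\asymp1/M$. For a resonance $\eta_*$ of a cylinder $\alpha$, define
$$e=M\sum_\sigma f_\sigma(\eta_*),$$
where the sum is over the $\sigma$ through which the flow enters $\alpha$. Because of the resonance, the phases match around the cylinder. Thus $e$ is a plane wave of frequency $(\eta_*,\kappa)$ multiplied by a bounded amplitude which has Lipschitz constant $O(1)$ and is supported inside $\alpha$. Its norm is $\asymp1$.

Let $\cS$ be the set of these functions with $\eta_*$ in the middle half of $J$. It has $O(1)$ elements.

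\begin{lem}\label{scar}
Let $e\in\cS$ and $c_j=\ave{\Psi_j,e}$. Then:
\begin{itemize}
\item[(a)] $\sum_{j\notin\cI}|c_j|^2\ll R^{-2}$.
\item[(b)] For $f=e$ or $f=f_\sigma(\eta)$,
$$\sum_j\overline{c_j}\ave{\Psi_j,f}=|\Gamma|^{-1}\ave{e,f}+O(T^{O(1)}/K).$$
\item[(c)] For $j\in\cI$ we have $|c_j|\leq C\|F_j\|_{2,J'}+r_j$, where $\sum r_j^2\ll1/R_1$ and $C\ll1$.
\end{itemize}
Moreover, if $R_0$ is large, then for every $\eta\in J''$ and every vector $(v_\sigma)$,
\begin{equation}\label{span}
\max_{e\in\cS}\Big|\sum_\sigma v_\sigma\ave{e,f_\sigma(\eta)}\Big|\gg\frac{|v|}M.
\end{equation}
\end{lem}
\begin{proof}
The $s$-derivative of the amplitude of $e$ has norm $O(1/M)$. So (a) follows from \eqref{resid}.

By Parseval's identity, the sum in (b) is $|\Gamma|^{-1}\sum_g\det(g)\ave{e\circ g,f}$. If $g\neq1$, then $g^{-1}\theta$ stays away from $\theta$. The integrand therefore oscillates with frequency $\gg K$ along the vertical lines, and one integration by parts gives (b).

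For (c), write $e=a_ge^{i(\eta_*y+\kappa s)}$ on $gP$, and extend $a_g$ by zero to the plane. Translate $a_g$ by $(y,s)$ with $|y|\leq1/R_1$ and $|s|\leq1/(LR_1)$. This changes it by $O(1/R_1)$, except on a boundary layer of $gP$ of area $O(1/R_1)$. Consequently all but $O(1/R_1)$ of the squared norm of $1_{gP}e$ lies at frequencies $(\eta,\kappa')$ with $|\eta-\eta_*|\leq R_1$ and $|\kappa'-\kappa|\leq LR_1$. By (i) and Plancherel's theorem, these frequencies contribute $O(\|F_j\|_{2,J'})$ to $c_j$. Bessel's inequality bounds the remainder $r_j$.

To prove \eqref{span}, fix a cylinder $\alpha$. Let the edges through which it is entered lie over $[y_{l-1},y_l]$, $1\leq l\leq r$, and let $v_l$ be their coefficients. For $e$ belonging to $\alpha$, the sum in \eqref{span} equals
$$\|b_0\|^2\sum_{l=1}^rv_l\int_{y_{l-1}}^{y_l}e^{i(\eta_*-\eta)y}dy=\frac{\|b_0\|^2}{i(\eta_*-\eta)}\sum_{l=0}^{r-1}u_le^{i(\eta_*-\eta)y_l}.$$
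Here $u_l=v_l-v_{l+1}$ for $l\geq1$, and $u_0=v_re^{-i\xi\cdot h_\alpha}-v_1$. Since $d\geq\delta_0$, we have $|u|\gg\max_l|v_l|$.

Let $\eta_*$ run through $r$ consecutive resonances. The last sums are then obtained from $u$, up to phases, by a Vandermonde matrix with the nodes $\exp(2\pi iy_l/(y_r-y_0))$. These nodes are uniformly separated, so one of the sums is $\gg|u|$. As $|\eta_*-\eta|\ll M$, and every $\sigma$ leads into some cylinder, \eqref{span} follows.
\end{proof}

For large $R$, parts (a) and (b) give $\sum_\cI|c_j|^2\gg1$. For large $R_1$, part (c) then gives $\sum_\cI\|F_j\|_{2,J'}^2\gg1$. By \eqref{peak} we have $\|Q^*\|_{2,J'}\gg_*1$. Since $Q^*\ll L^{1/2}$, this and \eqref{Qstar} imply
$$B^{1/p}\gg_*L^{1/2-1/p}.$$
Because $p>1$, the errors $L^{-1/2}$ in \eqref{peak} and \eqref{tail} are therefore $o(B^{1/p})$ as $K\to\infty$, and so is $L^{-10/p}$. In particular, (ii) and \eqref{Qstar} show that
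\begin{equation}\label{V}
V:=\|v\|_{p,J''}\asymp_*B^{1/p}.
\end{equation}
As $p\leq2$, Minkowski's inequality bounds the norm of $\ell^2(L^p)$ by that of $L^p(\ell^2)$. From \eqref{peak} and (iii), and from \eqref{tail} and \eqref{sigma}, we obtain for large $M$
\begin{equation}\label{minkowski}
\sum_{j\in\cI}\|F_j\|_{p,J'}^2\ll_*\Big(\frac BM\Big)^{2/p},\qquad\sum_{j\in\cI}\|F_j\|_{p,J''}^2\ll\frac{R^2V^2}{M^2}.
\end{equation}

\subsection{A lower bound for the tails}
By \eqref{span} there is a single $e\in\cS$ with
$$\Big\|\sum_\sigma v_\sigma\ave{e,f_\sigma}\Big\|_{p,J''}\gg V/M.$$
Fix it. Put $w_j=\int b_M(t)e^{i(\kappa_j-\kappa)t}dt$, so that $|w_j|\leq1$.

Regard $f_\sigma$ as a test function at frequency $\kappa_j$. The conjugate of its amplitude then has $s$-integral $w_je^{i(\kappa_j-\kappa)s_\sigma(y)}$, and the exponential is $1+O(R/M)$ for $j\in\cI$. Lemma \ref{transport} and \eqref{bessel} give
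$$\|\ave{\Psi_j,f_\sigma(\eta)}-w_j\Pi_j(\sigma,\eta)\|_{\ell^2(\cI)}\ll R^2/M^2.$$
Combining this with \eqref{tail} and Lemma \ref{scar}(a),(b), we find on $J''\times\Omega$
$$\sum_{j\in\cI}\overline{c_j}w_jF_j=\frac1{|\Gamma|}\sum_\sigma v_\sigma\ave{e,f_\sigma}+O\Big(\frac{|v|}{RM}\Big)+O_*\Big(\frac{Q^*}{M^2}+L^{-1/2}\Big).$$
Choose $R$ so that the first error is small compared with the main term in $L^p$. By \eqref{V} the second is small when $M$ and then $K$ are large. The triangle inequality yields
\begin{equation}\label{super}
\sum_{j\in\cI}|c_j|\,\|F_j\|_{p,J''}\gg V/M.
\end{equation}

\subsection{Selection of the eigenfunctions}
For $j\in\cI$ put
$$x_j=\frac MV\|F_j\|_{p,J''},\qquad x_j'=\Big(\frac MB\Big)^{1/p}\|F_j\|_{p,J'}+M^{1/2}\|F_j\|_{2,J''}.$$
By \eqref{super}, \eqref{minkowski} and \eqref{tail2},
$$\sum|c_j|x_j\gg1,\qquad\sum x_j^2\ll R^2,\qquad\sum x_j'^2\ll_*1,\qquad\sum|c_j|^2\ll1.$$
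Discard the indices with $|c_j|\leq2r_j$. This lowers the first sum by $O(R/\sqrt{R_1})$, which is small for a suitable $R_1$. Next discard those with $x_j\leq|c_j|/\Lambda$ or $x_j'\geq\Lambda|c_j|$. This lowers it by $O_*(1/\Lambda)$, which is small for a suitable $\Lambda$ independent of $M$.

Over the remaining indices we still have $\sum|c_j|x_j\gg1$, and hence $\sum|c_j|^2\gg R^{-2}$. Each of them satisfies
\begin{align*}
\|F_j\|_{p,J''}&\gg_*|c_j|B^{1/p}/M,&\|F_j\|_{p,J'}&\ll_*|c_j|(B/M)^{1/p},\\
\|F_j\|_{2,J''}&\ll_*|c_j|M^{-1/2},&\|F_j\|_{2,J'}&\gg|c_j|.
\end{align*}
These inequalities give \eqref{shares}, and the indices contribute $\gg_*1$ to \eqref{total}. There are $\gg LK$ admissible intervals $\cK$. Taking the union of the corresponding sets of indices proves Proposition \ref{block}.\qed

\section{Proof of Theorem \ref{main}}\label{sec-proof}

\subsection{Many scales}
Let $1<p\leq2$. Fix $M$ so large that the constant of Proposition \ref{block} satisfies $C/M\leq\frac12$ and, if $p<2$, also $M^{1-p}/C\geq2C/M$. From now on constants may depend on $M$. Write $R_0M=2^{m_0}$.

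Apply (F2) to a non-zero function $\phi\geq0$ supported in $\cV_M$. For large $K$, there is a set of $\theta$ of at least half the measure of our arc for which
$$\big|\{t\in[n/2,\,n-m_0-1]:X_{\theta,2^t}\in\cV_M\}\big|\gg n.$$
For each such $\theta$ choose $u(\theta)\in[0,1)$ so that $L=2^{m+u(\theta)}$ is of this kind for $\gg n$ integers $m$. Call these integers the {\em special scales} of $\theta$. Choose a set $\Theta$ of $\gg K/T$ such directions, with mutual distances at least $10T/K$.

In the original momentum coordinates, put
$$\cB_j(\theta,S)=\bigcup_{g\in\Gamma}g^{-1}\{\eta\theta^\perp+(k_j+\varrho)\theta:\eta\in S,\ |\varrho|\leq\varrho_0\}.$$
The sets $\cB_j(\theta,[0,2^{n+u(\theta)}))$, $\theta\in\Theta$, are disjoint. For $0\leq m\leq n$, let $\cP_m$ be the partition of $\R^2$ obtained by cutting each of these $\eta$-intervals into pieces of length $2^{m+u(\theta)}$, with the rest of the plane as one more cell. The partitions are nested.

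At a special scale $m$, the cells of $\cP_m$ belonging to $\theta$ are the windows of $X_{\theta,L}$, and the cells of $\cP_{m+m_0}$ are intervals $J$ as in Proposition \ref{block}. For a union of windows $S$, the integral of $\mu_j^{p/2}$ over $\cB_j(\theta,LS)$ is $\|F_j\|_{p,S}^p$ times a factor independent of $S$. For $p=2$ this factor is $|\Gamma|/4\pi^2$.

Define
$$G_j=\sum\mu_j(\cB_j(\theta,LJ_j')),$$
where the sum is over $\theta\in\Theta$, the special scales of $\theta$, and those $J$ for which $j\in\cG$. Each value of $m$ contributes at most $1$, so $G_j\leq n$. There are $\gg T/L$ intervals $J$ at each special scale, and \eqref{total} gives
\begin{equation}\label{gain}
\sum_{K\leq k_j\leq2K}G_j\gg\frac KT\cdot n\cdot\frac TL\cdot LK=nK^2.
\end{equation}

\subsection{The gap between the entropies}
Take $p=2q$, and let $\nu_j=\mu_j^q/\int\mu_j^q$. The relative entropy of $\mu_j$ with respect to $\nu_j$ is
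$$\int\mu_j\log\frac{\mu_j}{\nu_j}\,d\xi=(1-q)\big(H_q(\psi_j)-H_1(\psi_j)\big).$$
Let $\mathcal D_m$ be the corresponding relative entropy on the partition $\cP_m$. It is non-negative, non-increasing in $m$, and bounded by the integral above.

By the chain rule, $\mathcal D_m-\mathcal D_{m+m_0}$ is the $\mu_j$-weighted sum of the relative entropies conditional on the cells of $\cP_{m+m_0}$. In a cell $J$ with $j\in\cG$, condition further on $J_j'$, and retain only the division into $J_j''$ and its complement. By \eqref{shares} and the choice of $M$, the conditional probabilities of $J_j''$ under $\mu_j$ and $\nu_j$ differ by at least $C/M$. By Pinsker's inequality the cell contributes at least $2(C/M)^2\mu_j(\cB_j(\theta,LJ_j'))$. Summing over $m$ gives
$$m_0(1-q)(H_q-H_1)\geq\sum_m(\mathcal D_m-\mathcal D_{m+m_0})\gg G_j.$$
As $n\asymp\log K$, \eqref{gain} proves the second inequality in \eqref{mean}. Since $G_j\leq n$, it also shows that $G_j\gg n$ for $\gg K^2$ indices. This proves \eqref{individual}.

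\subsection{The information dimension}
Now take $p=2$, and let $S_m$ be the Shannon entropy of $\mu_j$ on $\cP_m$. For $j\in\cG$, the conditional probability of $J_j''$ in $J_j'$ lies between $1/(CM)$ and $\frac12$. The same use of the chain rule gives $S_0\gg G_j$.

It remains to compare $S_0$ with $H_1$. For $U\in\cP_0$ let $\mu_j^*(U)$ be the supremum of the density on $U$. The bounded cells are unions of rectangles with sides at least $1$, and $\psi_j$ has bounded support. The Sobolev inequality and Plancherel's theorem therefore give $\sum_U\mu_j^*(U)\ll1$. By Jensen's inequality,
$$H_1(\psi_j)\geq-\sum_U\mu_j(U)\log\mu_j^*(U)\geq S_0-\log\sum_U\mu_j^*(U)\geq S_0-O(1).$$
The first inequality in \eqref{mean} follows from \eqref{gain}. This proves the theorem when $X$ does not cover a torus.\qed

\section{Almost integrable billiards}\label{sec-torus}

Suppose that the periods form a lattice $\cL$. Then $X$ covers $\T=\R^2/\cL$ with degree at least two. Averaging over the fibres commutes with the Laplacian and with $\Gamma$, so a basis of old and new eigenfunctions exists. Let $\Sigma'$ be the image of $\Sigma$. The functions with zero sum on a fibre form a non-zero flat unitary bundle $E$ over $\T\setminus\Sigma'$, with finite monodromy. The new eigenfunctions are sections of $E$.

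We repeat the argument on the marked torus $(\T,\Sigma')$, with chains and test functions taking values in $E$. These test functions are orthogonal to the old eigenfunctions, so Parseval's identity in Lemma \ref{scar} involves only new ones. In Lemma \ref{pattern}, a slice of $gP$ is viewed as a segment on $\T$ whose coefficient is the projection to $E$ of the indicator of its sheet. Three further points change.

{\em The periodic surface.} Fact (F2) applies to marked tori, as one sees by passing to a Galois cover branched over all the marked points. For $Z$ we take a rotation of $(\T,\Sigma')$ in which a lattice vector is vertical. The monodromy takes values in a fixed finite group. Hence only finitely many bundles occur on the cell complex of $Z$, and all constants are uniform.

{\em The boundary map.} We let $W$ be the wedge product of all the columns of $\partial_\xi$. An element of the kernel of $\partial_\xi$ is a function on $X\setminus\Sigma$ which has zero sum on the fibres and is locally a constant multiple of a fixed plane wave. If it is non-zero, the plane wave is invariant under all the periods of $X$. The function is then pulled back from $\T$, which is a contradiction. This holds for every unitary character of $\cL$. By compactness $|W|\gg1$ for all real $\xi$, and this replaces Lemma \ref{twist}.

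{\em The resonances.} The coefficient $1-e^{-i\xi\cdot h_\alpha}$ becomes $1-e^{-i\xi\cdot h_\alpha}U_\alpha$, where $U_\alpha$ is the monodromy around the cylinder. There is a fixed $N$ with $U_\alpha^N=1$, and we define $d$ and the resonances using $N\xi\cdot h_\alpha$. Then \eqref{elim} and (i)--(iii) hold as before. We form the superscars from an orthonormal basis of eigenvectors of $U_\alpha$, each at those resonances for which the section is single-valued. The Vandermonde argument for \eqref{span} applies to each eigenvector separately.

Proposition \ref{block} therefore holds with $\cG$ consisting of new eigenfunctions. The old ones have $H_q-H_1\geq0$ and $H_1\geq-O(1)$, so section \ref{sec-proof} applies unchanged. This completes the proof of Theorem \ref{main}.\qed

\section{Proofs of Proposition \ref{upper} and Lemma \ref{subh}}\label{sec-aux}

\subsection{Proof of Proposition \ref{upper}}
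By monotonicity we may take $\frac12<q<1$. By Jensen's inequality it suffices to show that $\ave{\int\mu_j^q}_K\ll K^{1-q}$.

The Dirichlet heat kernel is dominated by that of the plane, so $\ave{|\psi_j(x)|^2}_K\ll1$. Let $1\leq\rho\leq K$. On the layer within $2/\rho$ of $\partial P$, the mean of $\int|\psi_j|^2$ is therefore $O(1/\rho)$. By Caccioppoli's inequality, the mean of $\int|\nabla\psi_j|^2$ there is $O(K^2/\rho)$.

Let $\chi$ be a smooth cut-off at scale $1/\rho$, which vanishes near $\partial P$ and equals $1$ in $P$ outside the layer. Then
$$\ave{\|(1-\chi)\psi_j\|^2}_K\ll1/\rho,\qquad\ave{\|(\Delta+k_j^2)(\chi\psi_j)\|^2}_K\ll\rho K^2.$$
Hence the mean mass of $\mu_j$ on $\{||\xi|-k_j|\geq\rho\}$ is $O(1/\rho)$. By H\"older's inequality, the shell at distance $\asymp\rho$ from the circle contributes $O((K\rho)^{1-q}\rho^{-q})$. Summing over dyadic $\rho$, and adding the central shell, gives $O(K^{1-q})$ for the disc $|\xi|\leq4K$.

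For $\rho=K$ we also have $\ave{\|\nabla((1-\chi)\psi_j)\|^2}_K\ll K$. Thus the mean of $\int_{|\xi|\geq4K}|\xi|^2\mu_j$ is $O(K)$. By H\"older's inequality the exterior of the disc contributes $O(K^{2-3q})$, which is $O(K^{1-q})$.\qed

\subsection{Proof of Lemma \ref{subh}}
We may assume that the interval is centred at $0$ and has length between $A$ and $2A$. On the disc of radius $8A$ we have $|u|\ll A$. The Riesz representation gives
$$u(z)=\int\log|z-w|\,d\nu(w)+h(z),$$
where $\nu\geq0$ has mass $O(A)$, and $|\nabla h|\ll1$ on the disc of radius $2A$.

Put $w^*=w+6i$ if $\im w\geq0$, and $w^*=w-6i$ otherwise. If $x$ is real and $|z-x|\leq3$, then $|z-w|\leq|z-w^*|$. Using $\log|1+t|\leq\operatorname{Re}t+\frac12|t|^2$, we obtain
$$u(z)-u(x)\leq O(1)+3\Big|\int\frac{d\nu(w)}{x-w^*}\Big|+5\int\frac{d\nu(w)}{|x-w^*|^2}+\int\log\Big|\frac{x-w^*}{x-w}\Big|\,d\nu(w).$$
The last two terms are non-negative, and their integrals over $x\in\R$ are $O(A)$. The Cauchy transform is a combination of Poisson integrals with $L^1$ norm $O(A)$ and their Hilbert transforms. By Kolmogorov's weak type inequality, it exceeds $t$ in modulus on a set of measure $O(A/t)$. So the exceptional set has relative measure $O(1/\log\lambda)$.\qed

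\end{document}
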